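\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HdC}{\mathbf H^{2}_{\mathbb C}}
\newcommand{\Hbar}{\overline{\mathbf H}{}^{2}_{\mathbb C}}
\newcommand{\bc}{{\bf c}}
\newcommand{\bp}{{\bf p}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bv}{{\bf v}}
\newcommand{\bk}{{\bf k}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Discreteness in the complex hyperbolic Riley slice}
\author{Claude}
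\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $A$ and $B$ be non-commuting unipotent elements of ${\rm PU}(2,1)$ with unipotent product. We prove that they generate a discrete free group if and only if their commutator is not elliptic. When the commutator is parabolic, an index three extension of the group uniformises the Whitehead link complement. Both statements were conjectured by Parker and Will. The first follows from a criterion for groups generated by two maps of order three whose product has real trace. This criterion also determines the discrete and faithful representations of the modular group in the full isometry group of the complex hyperbolic plane.
\end{abstract}

\section{Introduction}

This paper concerns the space
$$
\mathcal U=\bigl\{(A,B)\in{\rm PU}(2,1)^2\ :\ A,\ B,\ AB\hbox{ unipotent},\ AB\neq BA\bigr\}/{\rm PU}(2,1)
$$
of thrice punctured sphere groups acting on the complex hyperbolic plane $\HdC$ with unipotent boundary holonomy. Parker and Will \cite{PW1,PW2} showed that $\mathcal U$ is a surface and that all its groups have a three-fold symmetry: there are regular elliptic maps $J_1$, $J_2$ of order three with
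\begin{equation}\label{eq-AB}
A=J_1J_2,\qquad B=J_2J_1,\qquad [A,B]=(J_1J_2^{-1})^3.
\end{equation}
The \textit{complex hyperbolic Riley slice} is the part of $\mathcal U$ where $\la A,B\ra$ is discrete and free. Our aim is to determine it. Throughout, the identity counts as elliptic.

We first recall what is known. The classical Riley slice has a fractal boundary, along which infinitely many different words become parabolic. Parker and Will conjectured \cite[Section 1.6]{PW2} that in $\mathcal U$ the single word $[A,B]$ decides the matter, so that the slice is bounded by the curve $\mathcal P$ where $[A,B]$ is parabolic. One axis of $\mathcal U$ consists of the even subgroups of ideal triangle groups. There the statement is the Goldman--Parker conjecture \cite{GP}, proved by Schwartz \cite{S1,S3} and recently reproved by Gongopadhyay and Pratoussevitch \cite{GoP}. Using Ford domains, Parker and Will proved discreteness on a disc that meets $\mathcal P$ on the other axis but elsewhere falls short of it. The points of $\mathcal P$ on the two axes give two different spherical CR uniformisations of the Whitehead link complement \cite{S2,PW2}, and Parker and Will also conjectured that every point of $\mathcal P$ gives one.

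We prove both conjectures (Theorems \ref{thm-riley} and \ref{thm-whitehead}):

\begin{theorem*}
Let $(A,B)\in\mathcal U$. The group $\la A,B\ra$ is discrete and free if and only if $[A,B]$ is not elliptic. If $[A,B]$ is parabolic, the manifold at infinity of $\la J_1,J_2\ra$ is the Whitehead link complement.
\end{theorem*}

For the first assertion we only use that $A$ is non-elliptic with real trace. The result therefore holds in a three dimensional family (Theorem \ref{thm-main}):

\begin{theorem*}
Let $J_1,J_2\in{\rm SU}(2,1)$ be regular elliptic of order three, with $\tr(J_1J_2)$ real. They generate a discrete and faithful representation of $\Z_3*\Z_3$ if and only if neither $J_1J_2$ nor $J_1J_2^{-1}$ is elliptic.
\end{theorem*}

Representations of the modular group in ${\rm PU}(2,1)$ with parabolic cusp were studied in \cite{FK,GuP} and classified by Falbel and Parker \cite{FP}. We can drop the condition on the cusp and allow antiholomorphic isometries (Corollary \ref{cor-modular}):

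\begin{theorem*}
Let $\rho$ be a representation of ${\rm PSL}(2,\Z)=\la j,\iota\mid j^3=\iota^2=1\ra$ in ${\rm Isom}(\HdC)$ that fixes no boundary point. Then $\rho$ is discrete and faithful if and only if neither $\rho(j\iota)$ nor $\rho([j,\iota])$ is elliptic.
\end{theorem*}

We do not build fundamental domains. The main difficulty is that $J_1J_2^{-1}$ is screw parabolic at most points of $\mathcal P$, so that a wall which is not centred on its axis tends to cross its own translates. We use an antiholomorphic involution $\sigma$ exchanging $J_1$ and $J_2$, and take as a wall the union of the $\sigma$-invariant complex lines orthogonal to this axis. The translates of this wall by $J_1J_2^{-1}$ are automatically nested. It remains to separate walls that differ by a power of $J_1\sigma$, and this comes down to the sign of an explicit sequence of determinants.

Two of these ideas have close precedents. A Hermitian wall moved to one side by the critical element is central to \cite{GoP}, although the wall used there is a different one. The use of traces to detect antiholomorphic symmetries follows Will \cite{W}.

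The super-pinched groups of \cite{PW1}, in which $[J_1,J_2]$ is parabolic as well, do not satisfy our trace condition, and their discreteness remains open. It is natural to ask whether the three words $J_1J_2$, $J_1J_2^{-1}$ and $[J_1,J_2]$ suffice in general.

\section{Axes of groups generated by two maps of order three}

Background on complex hyperbolic geometry can be found in \cite{Gold}. We write $H(\bv)=\la\bv,\bv\ra$ for the Hermitian form of signature $(2,1)$, linear in the first variable, and $V$ for the set of non-zero vectors with $H(\bv)\le0$.

\subsection{Isometries and Hermitian forms.}

An isometry of $\HdC$ lifts to a unitary or antiunitary map of $\C^3$, unique up to a unit scalar, which we denote by the same letter. For a Hermitian form $Z$ we write $Z(\bv)=Z(\bv,\bv)$, and we define the operator $\widehat Z$ by $Z(\bv,\bv')=\la\widehat Z\bv,\bv'\ra$. If $g$ is an isometry, then $Z\circ g$ is a Hermitian form with operator $g^{-1}\widehat Zg$.

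\begin{lemma}\label{lem-lox}
If $Z(g\bv)>Z(\bv)$ for all $\bv\in V$, then the isometry $g$ is loxodromic.
\end{lemma}

\begin{proof}
An elliptic or parabolic isometry satisfies $g\bv=\lambda\bv$ for some $\bv\in V$ and some $\lambda$ of modulus one.
\end{proof}

To a non-elliptic $g\in{\rm PU}(2,1)$ we attach a fixed point $c(g)\in\C P^2$. It is the pole of the complex axis if $g$ is loxodromic or screw parabolic, and the boundary fixed point if $g$ is unipotent. Then $c(g^{-1})=c(g)$, and $c(hgh^{-1})=h(c(g))$ for every isometry $h$.

\subsection{Existence of an antiholomorphic symmetry.}

\begin{proposition}\label{prop-sigma}
Let $J_1,J_2\in{\rm SU}(2,1)$ be regular elliptic of order three. Suppose that $\tr(J_1J_2)$ is real and that $\la J_1,J_2\ra$ acts irreducibly on $\C^3$. Then $J_2=\sigma J_1\sigma$ for an antiunitary involution $\sigma$.
\end{proposition}

\begin{proof}
By Lawton \cite{Law}, an irreducible pair $(X,Y)$ in ${\rm SL}(3,\C)$ is determined up to conjugacy by the traces of $X$, $Y$, $XY$, $XY^{-1}$, $[X,Y]$ and their inverses. We have $\tr J_i=0$, and $\tr g^{-1}=\overline{\tr g}$ in ${\rm SU}(2,1)$. So these traces agree for the pairs $(\overline J_1,\overline J_2)$ and $(J_2,J_1)$. Hence some antilinear map $\sigma$ exchanges $J_1$ and $J_2$ by conjugation. By Schur's lemma $H\circ\sigma$ is a multiple of $H$. The signature forces the factor to be positive, and we scale it to $1$. Then $\sigma^2$ is a unit scalar. It is real because it commutes with $\sigma$, and its determinant is positive, so it equals $1$.
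\end{proof}

In this situation we put $J=J_1$, $R=J\sigma$ and $L=J^{-1}\sigma$. As isometries,
$$
R^2=J_1J_2,\qquad RL=J_1J_2^{-1},\qquad L=\sigma R^{-1}\sigma .
$$

\subsection{A normal form.}

\begin{proposition}\label{prop-normal}
Suppose in addition that $RL$ is not elliptic. After multiplying $J$ by a unit scalar, there is a basis $\bc_1,\bc_2,\bc_3$, with $\bc_1$ lifting $c(RL)$ and $\bc_2$ lifting $c(LR)$, in which
\begin{gather}
J(v_1,v_2,v_3)=(v_2,\ \bar bv_3,\ \bar av_1),\qquad
\sigma(v_1,v_2,v_3)=(\bar v_1+\alpha\bar v_3,\ \bar v_2+\beta\bar v_3,\ -\bar v_3),\label{eq-maps}\\
\la\bc_i,\bc_i\ra=\e,\qquad \la\bc_1,\bc_2\ra=-1,\qquad \la\bc_3,\bc_1\ra=-a,\qquad \la\bc_2,\bc_3\ra=-b.\label{eq-gram}
\end{gather}
Here $|a|=|b|=1$, the numbers $\alpha$, $\beta$ are real, $\e\ge0$, and
\begin{equation}\label{eq-rel}
a+\bar a=\beta-\e\alpha,\qquad b+\bar b=\alpha-\e\beta .
\end{equation}
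\end{proposition}

\begin{proof}
The involution $\sigma$ conjugates each of $RL$ and $LR$ to its inverse, and $J$ conjugates $LR$ to $(RL)^{-1}$. So we can choose lifts with $\sigma\bc_1=\bc_1$, $\sigma\bc_2=\bc_2$ and $J\bc_2=\bc_1$. The vectors $\bc_1,\bc_2,J\bc_1$ are independent, as otherwise the span of $\bc_1$ and $\bc_2$ would be invariant under $J$ and $\sigma$.

Let $\bc_3=aJ\bc_1$, with the unit $a$ chosen so that $\sigma\bc_3=\alpha\bc_1+\beta\bc_2-\bc_3$ for some $\alpha$, $\beta$. These are real because $\sigma^2=1$. As $J^3$ is a unit scalar, we get \eqref{eq-maps}. The product $\la\bc_1,\bc_2\ra$ is real. It is non-zero, since otherwise invariance under $J$ would make the Gram matrix scalar. We make it $-1$ by scaling the basis and, if necessary, replacing $(\bc_2,J)$ by $(-\bc_2,-J)$. Invariance under $J$ gives \eqref{eq-gram}. Finally, \eqref{eq-rel} says that $\la\sigma\bc_3,\bc_i\ra=\overline{\la\bc_3,\bc_i\ra}$ for $i=1,2$.
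\end{proof}

Conversely, any parameters satisfying \eqref{eq-rel} define a Hermitian form $H$, possibly degenerate, with $H\circ J=H\circ\sigma=H$. The normal form has the symmetry
\begin{equation}\label{eq-swap}
(\bc_1,\bc_2,J,R,L,\alpha,\beta,a,b)\longmapsto(\bc_2,\bc_1,J^{-1},L,R,\beta,\alpha,\bar b,\bar a).
\end{equation}

\subsection{Parameters.}

The following quantities are unchanged by \eqref{eq-swap}:
$$
s=ab+\bar a\bar b,\qquad t=\alpha\beta-a\bar b-\bar ab,\qquad
w=\alpha^2+\beta^2-\e\alpha\beta,\qquad \Delta=s+3\e-\e^3 .
$$
The Gram matrix \eqref{eq-gram} has determinant $-\Delta$. Since
\begin{equation}\label{eq-Delta}
\Delta=(2+s)-(2+\e)(1-\e)^2=(2-\e)(1+\e)^2-(2-s),
\end{equation}
the condition $\Delta>0$ implies $s>-2$ and $\e<2$. From \eqref{eq-rel} we obtain
\begin{equation}\label{eq-wt}
w=\alpha^2+\beta(a+\bar a)=\beta^2+\alpha(b+\bar b),\qquad t=s+\e w .
\end{equation}
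Adding the equations \eqref{eq-rel} and squaring gives $(1-\e)^2(\alpha+\beta)^2=(s+2)(\alpha\beta+2-t)$. Together with $(\alpha+\beta)^2=w+(2+\e)\alpha\beta$, this yields
\begin{equation}\label{eq-sum}
\Delta(\alpha+\beta)^2=(s+2)\bigl(w+(2+\e)(t-2)\bigr),\qquad \Delta\,\alpha\beta=w+\e^2w+st-4 .
\end{equation}

\begin{definition}
Parameters $(\e,a,b,\alpha,\beta)$ satisfying \eqref{eq-rel} are \textit{admissible} if
$$
\e,\alpha,\beta\ge0,\qquad \Delta>0,\qquad t\ge2,\qquad w\ge3 .
$$
\end{definition}

\begin{lemma}\label{lem-adm}
If neither $R$ nor $RL$ is elliptic, the parameters in Proposition \ref{prop-normal} can be taken admissible.
\end{lemma}

\begin{proof}
The signature gives $\Delta>0$. There is a null vector with $R\bv=\lambda\bv$, and then $R^2$ has eigenvalues $|\lambda|^2,1,|\lambda|^{-2}$. By \eqref{eq-maps} and \eqref{eq-wt} its trace is $w$, so $w\ge3$.

The map $RL$ acts on $\C^3/\C\bc_1$ by
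\begin{equation}\label{eq-RL}
(v_2,v_3)\longmapsto\bigl(-\bar b^2(v_2+\beta v_3),\ \alpha\bar a\bar b(v_2+\beta v_3)-\bar a^2v_3\bigr),
\end{equation}
with trace $\bar a\bar bt$ and determinant $(\bar a\bar b)^2$. By the definition of $c(RL)$, the two eigenvalues are equal or have different moduli. Thus $|t|\ge2$. Since $t\ge s>-2$, we get $t\ge2$. Hence $\alpha\beta\ge t-2\ge0$, and replacing $\bc_3$ by $-\bc_3$ if necessary makes $\alpha,\beta\ge0$.
\end{proof}

\section{Constructing walls from axes}

In this section the parameters are admissible unless we say otherwise. Determinants of forms are taken in the basis $\bc_1,\bc_2,\bc_3$.

\subsection{Two Hermitian forms.}

Define
$$
Q_1(\bv)=2\Re(v_2\bar v_3)+\beta|v_3|^2,\qquad Q_2(\bv)=2\Re(v_1\bar v_3)+\alpha|v_3|^2 .
$$
Up to sign, $Q_i(\bv)=\det(\bv,\sigma\bv,\bc_i)$. So $Q_i\circ\sigma=-Q_i$, the kernel of $Q_i$ is $\C\bc_i$, and the wall $\{Q_i=0\}$ is the union of the $\sigma$-invariant projective lines through $\bc_i$. This section is devoted to the following result.

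\begin{proposition}\label{prop-key}
For all $\bv\in V$ and $n\ge1$ we have
$$
Q_1(R^n\bv)\ge Q_2(\bv)\quad\hbox{ and }\quad Q_2(L^n\bv)\ge Q_1(\bv).
$$
Both inequalities are strict when $n\ge2$.
\end{proposition}

The symmetry \eqref{eq-swap} exchanges the two inequalities, so it is enough to study
$$
N_m=Q_1\circ R^{m+1}-Q_2 .
$$
Writing $v=v_1+\alpha v_3$, we find
\begin{equation}\label{eq-N0}
N_0(\bv)=\beta|v|^2-2\Re\bigl((1+a\bar b)v\bar v_3\bigr)+\alpha|v_3|^2 .
\end{equation}
This form in $(v,v_3)$ has determinant $t-2$, which settles the case $n=1$. For $m\ge1$ we will show that $N_m+\mu H$ is positive definite for some $\mu>0$.

\subsection{A cubic polynomial.}

Let $\bu=\bc_2+\e\bc_1$ and $\bk=\bc_3-\sigma\bc_3+(b-\bar b)\bc_1$. For $m\in\Z$ put
$$
g_m=\Re Q_1(R^{m+1}\bk,R^{m+1}\bu),\qquad f_m=\frac{Q_1(R^m\bc_1)+Q_2(L^m\bc_2)}{\alpha+\beta}.
$$

\begin{lemma}\label{lem-cubic}
We have $\det(N_m+\mu H)=-\Delta\mu^3+(g_m-2\e)\mu-(\alpha+\beta)f_m$.
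\end{lemma}

\begin{proof}
Put $Z=Q_1\circ R^{m+1}$. The matrix of $Q_i$ is singular with adjugate $-\bc_i\bc_i^*$, and the matrix of $R$ has determinant of modulus one. Therefore
$$
\det(Z-Q_2)=Q_2(R^{-m-1}\bc_1)-Z(\bc_2)=-(\alpha+\beta)f_m,
$$
where we used $R\bc_2=\bc_1$ and $R^{-m}\bc_2=\sigma L^m\bc_2$.

Since $Q_i\circ\sigma=-Q_i$, we have $\tr\widehat Q_i=0$, and so $\tr\widehat Z=0$. The formula for the adjugate then gives $\tr\widehat Z^2=\tr\widehat Q_i^2=-2\e/\Delta$. Next we claim that
$$
\Delta\,Q_2(\bv)=-\Re\bigl(\la\bv,\bu\ra\la\bk,\bv\ra\bigr).
$$
Indeed, $\bu$ and $\bk$ are orthogonal to $\bc_2$, with $\sigma\bu=\bu$ and $\sigma\bk=-\bk$. So both sides are Hermitian forms on $\C^3/\C\bc_2$ that change sign under $\sigma$, and such forms are proportional. The coefficient of $v_1\bar v_3$ on the right is $(1-\e^2)(\e+\bar a\bar b)+(\e\bar a+b)(a+\e\bar b)=\Delta$, which proves the claim. It follows that $\tr(\widehat Z\widehat Q_2)=-g_m/\Delta$. Now substitute into
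$$
\det(N_m+\mu H)=-\Delta\bigl(\mu^3-\tfrac12\mu\tr\widehat N_m^2\bigr)+\det N_m.
$$
\end{proof}

\subsection{Computing the coefficients.}

Define $h_k$ for $k\in\Z$ by $h_{-2}=h_{-1}=0$ and $h_k-(w-1)h_{k-1}+h_{k-2}=1$. Thus $h_0=h_{-3}=1$ and $h_1=h_{-4}=w$. With $\omega=w-3$ we have
\begin{equation}\label{eq-conic}
(h_k-h_{k-1})^2=\omega h_kh_{k-1}+h_k+h_{k-1},
\end{equation}
because the difference of the two sides is independent of $k$ and vanishes for $k=-1$. By induction, $h_k-h_{k-1}\ge k+1$ for $k\ge0$.

\begin{lemma}\label{lem-closed}
Write $(x,y,z)=(h_k,h_{k-1},h_{k-2})$. Then
\begin{align*}
f_{2k}&=ty^2+(1-\e)yz-z^2,\\
f_{2k+1}&=txy+(1-\e)xz-yz+x,\\
g_{2k}&=t^2xy-\e wty^2+\e^2wyz+(w-4)z^2+\e tx-2(y-z),\\
g_{2k+1}&=t^2x^2-\e wtxy+\e^2wy^2+(w-4)yz-\e ty+(w-2)(x-y)-2(y-z).
\end{align*}
\end{lemma}

\begin{proof}
We show that both sides satisfy the same linear recurrence of order eight, and then compare eight consecutive values.

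The map $R^2$ has eigenvalues $\lambda^2,1,\lambda^{-2}$, where $\lambda\ge1$ and $\lambda^2+\lambda^{-2}=w-1$. So the antilinear map $R$ is triangular in some basis, with diagonal $\lambda,1,\lambda^{-1}$. The operator $Z\mapsto Z\circ R$ on Hermitian forms then has eigenvalues $\lambda^2,\lambda^{-2},\pm\lambda,\pm\lambda^{-1},\pm1$ and $1$. It fixes $H$ and preserves the hyperplane $\tr\widehat Z=0$, which contains $Q_1$ and $Q_2$. The same is true for $L$. Hence $f_m$ and $g_m$ satisfy the recurrence with characteristic polynomial
$$
(X^2-1)\bigl(X^2-(w-1)X+1\bigr)\bigl(X^4-(w-1)X^2+1\bigr).
$$
For $w>3$ we have $h_k=C\lambda^{2k}+C'\lambda^{-2k}+C''$, and the extreme terms of a product $h_ih_j$ depend only on $i+j$. So in the stated formulae the coefficients of $\lambda^{\pm2m}$ do not depend on the parity of $m$, and these formulae satisfy the same recurrence. By continuity they do so for $w=3$ as well.

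For the initial values, let $\bp_n=R^n\bc_1$. Put $(a_n,b_n)=(a,b)$ for even $n$ and $(a_n,b_n)=(\bar a,\bar b)$ for odd $n$. We have $\bp_{-1}=\bc_2$, $a\bp_1=\bc_3$ and $b\bp_{-2}=\sigma\bc_3$. Applying $R^n$ gives
\begin{gather}
a_n\bp_{n+1}+b_n\bp_{n-2}=\alpha\bp_n+\beta\bp_{n-1},\qquad R^n\bu=\bp_{n-1}+\e\bp_n,\label{eq-p}\\
R^n\bk=2b_n(\bp_n-\bp_{n-2})+\beta R^n\bu=2a_n\bp_{n+1}-2\bar b_n\bp_n-\beta R^n\bu .\label{eq-k}
\end{gather}
The form $Q_1(\bv,\bv')=v_2\bar v_3'+v_3\bar v_2'+\beta v_3\bar v_3'$ only involves the last two coordinates. Using \eqref{eq-p} and \eqref{eq-wt}, we obtain the following table.
{\footnotesize
$$
\begin{array}{r|l|l|l|l}
n&\hbox{last coordinates of }\bp_n&Q_1(\bp_n)&Q_1(\bp_n,\bp_{n-1})&Q_1(\bp_n,\bp_{n-2})\\ \hline
-4&(\bar b(w\beta-a),\ \alpha-w\bar b)&s\alpha+(w-w^2)\beta&&\\
-3&(w-\alpha\bar b,\ -\beta)&-w\beta&w\alpha+(w-w^2)b-\beta ab&\\
-2&(\beta\bar b,\ -\bar b)&-\beta&\alpha-w\bar b&\bar a-w\beta\\
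-1&(1,\ 0)&0&-b&-\beta\\
0&(0,\ 0)&0&0&0\\
1&(0,\ \bar a)&\beta&0&\bar a\\
2&(-a\bar b,\ \alpha)&t\alpha&ta+b&0\\
3&(-\alpha\bar b,\ w\bar a-\beta)&w(t\alpha+\beta)&t(w\bar a-\beta)+\beta\bar a\bar b&w(\beta-a)+\alpha ab\\
4&(\bar b(\beta-wa),\ w\alpha-\bar b)&w^2t\alpha+w(a+\bar a)-\beta&wt(wa-\beta)+w\beta ab+\alpha&wt\alpha+\bar a
\end{array}
$$}
By \eqref{eq-swap}, we get $Q_2(L^m\bc_2)$ for $-4\le m\le3$ by exchanging $\alpha$ and $\beta$ in $Q_1(\bp_m)$. Thus
$$
(f_{-4},\dots,f_3)=\bigl(s+w-w^2,\ -w,\ -1,\ 0,\ 0,\ 1,\ t,\ w(t+1)\bigr).
$$
To compute $g_{n-1}$, use the first expression in \eqref{eq-k} for $n\ge0$ and the second for $n<0$. Reduce by \eqref{eq-rel} and \eqref{eq-wt}, and for $g_2$ and $g_3$ also by the second identity in \eqref{eq-sum}. The result is
\begin{align*}
g_{-4}&=w^3-4w^2+2w-2-\e ws,& g_0&=\e t,\\
g_{-3}&=w^2-3w-\e s,& g_1&=t^2+w-2,\\
g_{-2}&=w-2,& g_2&=wt^2-2,\\
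g_{-1}&=2,& g_3&=(w^2-w)t^2+wst+w^2-3w-\e s .
\end{align*}
For $k=-2,-1,0,1$ the triple $(x,y,z)$ is $(0,1,w)$, $(0,0,1)$, $(1,0,0)$, $(w,1,0)$. Since $\e w=t-s$, the stated formulae give exactly these values.
\end{proof}

\subsection{An estimate.}

\begin{lemma}\label{lem-est}
Let $m\ge1$. Then $g_m>2\e$, and $\det(N_m+\mu_mH)>0$ for $\mu_m=\sqrt{(g_m-2\e)/(3\Delta)}$.
\end{lemma}

\begin{proof}
Put $P=g_m-2\e$. We will find positive numbers $P_0,P_1,F$ such that
\begin{equation}\label{eq-goal}
P\ge P_0+(s+2)P_1,\qquad f_m\le F,\qquad P_0^2P_1>\bigl(w+4(t-2)\bigr)F^2 .
\end{equation}
Then $P>0$. By the inequality of the means and \eqref{eq-sum},
$$
4P^3\ge27(s+2)P_0^2P_1>27\Delta(\alpha+\beta)^2F^2 .
$$
This suffices, since the determinant at $\mu_m$ equals $\sqrt{4P^3/(27\Delta)}-(\alpha+\beta)f_m$. In each case below we eliminate $\e$ by means of $\e w=(t+2)-(s+2)$.

\medskip\noindent\textit{The cases $m=1,2$.} Take $P_0=g_m-2(t+2)/w$, $P_1=2/w$ and $F=f_m$. Put $\tau=t-2$. For $m=1$ we have $F=1$ and $P_0\ge w-\frac23+\frac{10}3\tau$. For $m=2$ we have $F=t$ and $P_0\ge t(wt-\frac73)$. In both cases $P_0\ge\frac79(w+2\tau)F$, so $2P_0^2>w(w+4\tau)F^2$, as required.

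\medskip
For $m\ge3$ we use the inequalities $\e^2\ge2\e-1$ and $w+4(t-2)\le wt^3/8$, and the following remark. Suppose that $P_0(t)=C_2t^2-C_1t+C_0$ with $C_1\ge\max(C_0,0)$. Then $P_0(t)/t^2$ is non-decreasing for $t\ge2$, so $P_0(t)\ge t^2P_0(2)/4$.

\medskip\noindent\textit{The case $m=2k\ge4$.} Put $U=y-z$, so that $U\ge2$ and $z\ge1$. As $f_m\le(t+1)y^2$, we take $F=\frac32ty^2$. From $x-1\ge(w-2)y\ge wy/3$ we get $\e(tx-2)\ge\e wty/3$. Therefore
$$
P\ge t^2xy-wzU-4z^2-2U-\e wP_1,\qquad\hbox{where }\ P_1=y\bigl(ty-2z-\tfrac t3\bigr)\ge\tfrac56tyU .
$$
This gives the first part of \eqref{eq-goal}, with
$$
P_0(t)=t^2y\bigl(x-y+\tfrac13\bigr)-2ty\bigl(U-\tfrac13\bigr)+(1-\omega)zU-2U .
$$
Here $C_1\ge yU\ge C_0$. Using $x-y=U+\omega y+1$ and $U^2=\omega yz+y+z$, we find
$$
P_0(2)=y\bigl(U+\tfrac{11}3\bigr)+z+\omega(4y^2-yz-zU)\ge y\bigl(U+\tfrac{11}3\bigr).
$$
The last part of \eqref{eq-goal} now follows from $5U(U+\frac{11}3)^2>27wy$. This holds because $(U+\frac{11}3)^2\ge\frac{32}3(U+1)$ and $U(U+1)=y(\omega z+2)\ge\frac23wy$.

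\medskip\noindent\textit{The case $m=2k+1\ge3$.} Put $U=x-y$ and $U'=y-z=U-1-\omega y$, so that $U\ge2$ and $U'\ge1$. As $f_m\le txy+x(z+1)\le(t+1)xy$, we take $F=\frac32txy$. We have $\e(ty+2)\le\e wt(y+1)/3$ and $(w-2)U-2U'\ge2-U$. Therefore
$$
P\ge t^2x^2-wyU'-4yz+2-U-\e wP_1,\qquad\hbox{where }\ P_1=y(tx-2y)+\tfrac t3(y+1)\ge tyU .
$$
This gives the first part of \eqref{eq-goal}, with
$$
P_0(t)=t^2\bigl(xU-\tfrac{y+1}3\bigr)-2t\bigl(yU+\tfrac{y+1}3\bigr)+(1-\omega)yU'+2-U .
$$
Again $C_1\ge yU\ge C_0$. By \eqref{eq-conic} we have $U^2=\omega xy+x+y$, and so
$$
P_0(2)=x(U+2)+\tfrac13(y-2)+\omega y(3x-y-U')\ge x(U+1).
$$
The last part of \eqref{eq-goal} now follows from $2U(U+1)^2>9wy$. This holds because $(U+1)^2\ge8(U-1)$ and $U(U-1)=y(\omega x+2)\ge\frac23wy$.
\end{proof}

\subsection{Ruling out the indefinite signature.}

By Lemma \ref{lem-est}, the form $N_m+\mu_mH$ has signature $(3,0)$ or $(1,2)$, and the signature is constant along any path of admissible parameters. We determine it by degenerating to a Fuchsian group.

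\begin{lemma}\label{lem-path}
Any admissible parameters are the start of a path of admissible parameters that tends to a point with $\e=1$, $a=b=\pm i$ and $\alpha=\beta>2$.
\end{lemma}

\begin{proof}
Write $a=e^{i(\xi+\eta)}$ and $b=e^{i(\xi-\eta)}$. Then $s=2\cos2\xi$, so $\cos\xi\neq0$, and \eqref{eq-rel} becomes
$$
(1-\e)(\alpha+\beta)=4\cos\xi\cos\eta,\qquad(1+\e)(\alpha-\beta)=4\sin\xi\sin\eta .
$$
If $\e=1$, increase $\alpha$ and $\beta$ by the same amount, which makes all the inequalities of admissibility strict. Then move $\e$ slightly, keeping $\xi$ and $\alpha+\beta$ fixed. So we may assume $\e\ne1$, in which case
$$
w=\frac{(2-\e)(2+s)}{(1-\e)^2}\cos^2\eta+\frac{(2+\e)(2-s)}{(1+\e)^2}\sin^2\eta .
$$
By \eqref{eq-Delta}, the first coefficient is greater than $4-\e^2$ and the second is smaller. Keep $\e$ and $\xi$ fixed and move $\eta$ to the nearest multiple of $\pi$. Then $w$, $t$ and $\alpha+\beta$ increase and $|\alpha-\beta|$ does not, so the parameters stay admissible. We arrive at $a=b$ and $\alpha=\beta$, where
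$$
a+\bar a=(1-\e)\alpha,\qquad t=\alpha^2-2,\qquad w=(2-\e)\alpha^2,\qquad\Delta=(1-\e)^2(\alpha^2-2-\e).
$$
Here $\alpha\ge2$. Now let $\e$ tend monotonically to $1$, and increase $\alpha$ slightly once $\e$ is close to $1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-key}]
Fix $m\ge1$ and consider the limit point in Lemma \ref{lem-path}. There $H(\bv)=|v_1-v_2-av_3|^2$. Its kernel $E$ is an $R$-invariant plane that does not contain $\bc_2$, and $Q_1=Q_2$ on $E$. Since $t>2$, formula \eqref{eq-N0} shows that $N_0$ is positive definite on $E$. On $E$ we have $N_m=\sum_{j=0}^mN_0\circ R^j$, so $N_m$ is positive definite there too. Hence $N_m+\mu H$ is positive definite on $\C^3$ for some large $\mu$.

This remains true at nearby points of the path. At such a point the cubic of Lemma \ref{lem-cubic} is concave on $(0,\infty)$ and positive at $\mu$ and at $\mu_m$. It is therefore positive in between, and $N_m+\mu_mH$ is positive definite. The signature is constant along the path, so this holds for the parameters we started with. Thus $N_m(\bv)>-\mu_mH(\bv)\ge0$ for $\bv\in V$.
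\end{proof}

\section{Discreteness}

\subsection{The criterion.}

\begin{theorem}\label{thm-main}
Let $J_1,J_2\in{\rm SU}(2,1)$ be regular elliptic of order three, with $\tr(J_1J_2)$ real. The representation of $\Z_3*\Z_3$ in ${\rm PU}(2,1)$ that they define is discrete and faithful if and only if neither $J_1J_2$ nor $J_1J_2^{-1}$ is elliptic. In that case every parabolic element of the group is conjugate to a power of $J_1J_2$ or $J_1J_2^{-1}$.
\end{theorem}

\begin{proof}
The condition is necessary, since elliptic elements of a discrete group have finite order. Assume that it holds, and let $\Gamma$ be the image of the representation.

Suppose first that $J_1$ and $J_2$ act reducibly. Then they have a common eigenvector. It is not null since $J_1$ is regular elliptic, and not negative since $J_1J_2$ is not elliptic. So $J_1$ and $J_2$ act on a complex line as rotations of order three, with non-elliptic products $J_1J_2^{\pm1}$. On this line they generate the even subgroup of the reflection group of a triangle with two angles $\pi/3$, whose third vertex is ideal or beyond infinity. The conclusions follow from Poincar\'e's polygon theorem.

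In the irreducible case we apply Propositions \ref{prop-sigma} and \ref{prop-normal} and Lemma \ref{lem-adm}. Then $J$ and $\sigma$ extend the representation to $\Z_3*\Z_2$. An element of infinite order in this group is conjugate to a positive word $g$ in $R$ and $L$. If $g$ is conjugate to a power of $R$, $L$ or $RL$, it is non-elliptic by hypothesis. Otherwise we may take
$$
g=R^{n_1}L^{n_2}\cdots R^{n_{2l-1}}L^{n_{2l}},
$$
with all $n_j\ge1$ and some $n_j\ge2$. Applying Proposition \ref{prop-key} to each block gives
\begin{equation}\label{eq-increase}
Q_1(g\bv)>Q_1(\bv)\quad\hbox{ for all }\bv\in V .
\end{equation}
So $g$ is loxodromic by Lemma \ref{lem-lox}. This proves faithfulness and the statement about parabolic elements. It also shows that elliptic elements of $\Gamma$ have finite order.

Finally, let $g\in\Gamma$ be so close to the identity that $gJ_1$ and $gJ_1^{-1}$ are regular elliptic. Then $(gJ_1)^{-1}$, $gJ_1^{-1}$ and their product $J_1$ have finite order, so each fixes a vertex of the Bass--Serre tree of $\Z_3*\Z_3$. By \cite[I.6.5]{Serre} they fix a common vertex, whose stabiliser must be $\la J_1\ra$. Hence $g\in\la J_1\ra$, and $\Gamma$ is discrete.
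\end{proof}

\subsection{The Riley slice.}

\begin{theorem}\label{thm-riley}
Let $(A,B)\in\mathcal U$. Then $\la A,B\ra$ is discrete and free if and only if $[A,B]$ is not elliptic.
\end{theorem}

\begin{proof}
If the group is discrete and free, then $[A,B]$ has infinite order and is not elliptic. Conversely, take $J_1$ and $J_2$ as in \eqref{eq-AB}, with lifts such that $\tr(J_1J_2)=3$. If $[A,B]$ is not elliptic, neither is $J_1J_2^{-1}$, and Theorem \ref{thm-main} applies. The words $J_1J_2$ and $J_2J_1$ freely generate a subgroup of index three in $\Z_3*\Z_3$.
\end{proof}

In the coordinates $(\theta,\phi,\psi)$ of \cite{PW1} for $(3,3,\infty)$ groups, $\mathcal U$ lies in the plane $\phi=-\theta$, where
\begin{equation}\label{eq-trace}
\tr(J_1J_2^{-1})=r\,e^{2i\theta/3},\qquad r=8\cos(2\theta)\sin^2(\psi).
\end{equation}
It is shown in \cite{PW1} that $J_1J_2^{-1}$ is never a complex reflection. By Goldman's trace criterion \cite{Gold}, the Riley slice is therefore the region
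$$
r^4-8r^3\cos(2\theta)+18r^2\ge27 .
$$
On the plane $\phi=\theta$ the trace $\tr(J_1J_2^{-1})=4-4\cos(2\theta)\cos(2\psi)$ is real. So Theorem \ref{thm-main} applies to the pair $(J_1,J_2^{-1})$, and the criterion there reads $\cos(2\theta)\cos(2\psi)\le1/4$. These two planes contain all the one parameter families listed in \cite[Section 5]{PW1}.

\subsection{Representations of the modular group.}

\begin{corollary}\label{cor-modular}
Let $\rho:\la j,\iota\mid j^3=\iota^2=1\ra\to{\rm Isom}(\HdC)$ fix no boundary point. Then $\rho$ is discrete and faithful if and only if neither $\rho(j\iota)$ nor $\rho([j,\iota])$ is elliptic.
\end{corollary}

\begin{proof}
Necessity is clear. For the converse, put $J_1=\rho(j)$, $I=\rho(\iota)$ and $J_2=IJ_1I$. Then $J_1J_2=\rho(j\iota)^2$ and $J_1J_2^{-1}=\rho([j,\iota])$ are not elliptic. The modular group has no normal subgroup of order two, so it is enough to treat $\la J_1,J_2\ra$.

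Suppose that $J_1$ is regular. If $I$ is antiholomorphic, then $\tr(J_1J_2)=\overline{\tr(J_2J_1)}$ is real. If $I$ is holomorphic, it conjugates $J_1J_2^{-1}$ to its inverse, so $\tr(J_1J_2^{-1})$ is real. In both cases Theorem \ref{thm-main} applies.

Otherwise $J_1$ and $J_2$ are complex reflections. They have no common fixed point in $\HdC$. They have none on the boundary either, as it would be unique and hence fixed by $I$. So they act on a common complex line as rotations of order three, and we conclude as in the reducible case of Theorem \ref{thm-main}.
\end{proof}

\section{Pinched groups and the Whitehead link}

In this section $(A,B)$ lies in the Riley slice, $\Gamma=\la J_1,J_2\ra$, and $\Omega\subset\partial\HdC$ is the domain of discontinuity of $\Gamma$. This group is irreducible. Indeed, a common eigenvector would give lifts with $\tr(J_1J_2)=3$ and $\tr(J_1J_2)+\tr(J_1J_2^{-1})=3$, making $J_1J_2^{-1}$ elliptic. So $R$ and $L$ are defined, and they are parabolic with distinct fixed points $q$ and $\sigma q$.

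\subsection{Geometric finiteness.}

\begin{proposition}\label{prop-gf}
The group $\Gamma$ is geometrically finite.
\end{proposition}

\begin{proof}
Suppose not. Kapovich and Liu \cite{KL} proved that the quotient of a negatively pinched Hadamard manifold by a geometrically infinite discrete group with bounded torsion contains closed geodesics leaving every compact set. Represent such a sequence by cyclic words in $R$ and $L$. We may assume that each word contains both letters and a block of length at least two. We pass to subsequences freely.

Cut each word at a junction between two blocks. As in \eqref{eq-increase}, the resulting element strictly increases $Q_i$, where $i=1$ if the block applied last is a power of $R$ and $i=2$ otherwise. So $Q_i$ is positive at its attracting fixed point and negative at its repelling one. The axes leave every compact set, so the two fixed points have a common limit, where $Q_i$ vanishes. We call it the limit of the junction.

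Consider a block $R^n$ whose initial and final junctions have limits $u$ and $v$. Thus $Q_2$ vanishes at $u$ and $Q_1$ at $v$.
\begin{itemize}
\item If $n\to\infty$, then $u=q$ or $v=q$, since $R^n\to q$ locally uniformly away from $q$.
\item If $n$ is constant, then $v=R^nu$, and $n=1$ by Proposition \ref{prop-key}. Moreover $LR$ fixes $u$, and so $RL$ fixes $v$. This is clear if $u=c(LR)$. Otherwise the projective line through $u$ and $c(LR)$ is preserved by $\sigma$ and $R^{-1}\sigma R$, hence by $LR$. By \eqref{eq-RL} and \eqref{eq-swap}, $LR$ acts non-trivially on the pencil of lines through $c(LR)$. The only lines of this pencil that it preserves are therefore the tangents to $\partial\HdC$ at its fixed points.
\end{itemize}
The corresponding statements hold for blocks $L^n$.

It follows that some block has length tending to infinity. By symmetry we may assume it is a power of $R$. One of its junctions has limit $q$, so one of $Q_1$, $Q_2$ vanishes at $q$. Consider the block of $L$ on the other side of this junction. If its length is constant, then $q$ is fixed by $RL$ or $LR$, and hence by $L$, which is false. If its length tends to infinity, its other junction has limit $\sigma q$. Then the other form vanishes at $\sigma q$, and hence at $q$. So $N_1$ vanishes at $q$, contrary to Proposition \ref{prop-key}.
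\end{proof}

\subsection{The manifold at infinity.}

\begin{theorem}\label{thm-whitehead}
If $[A,B]$ is parabolic, then $\Omega/\Gamma$ is homeomorphic to the Whitehead link complement.
\end{theorem}

\begin{proof}
We use the coordinates in \eqref{eq-trace}. The result is due to Parker and Will \cite{PW2} when $\theta=0$, and to Schwartz \cite{S2} when $\sin^2\psi=1$. Suppose that $\theta\neq0$. Each ray from the origin meets the curve of parabolic traces exactly once. So we can increase $|\theta|$ and adjust $\psi$ continuously, keeping $J_1J_2^{-1}$ screw parabolic, until $\sin^2\psi=1$. It is enough to show that the topology of $\Omega/\Gamma$ is locally constant along this path.

Fix $\Gamma$ on the path and let $\Gamma'$ be a nearby group on it, with domain of discontinuity $\Omega'$. By Theorem \ref{thm-main}, the maximal parabolic subgroups of $\Gamma$ are conjugate to those generated by $T_1=J_1J_2$ and $T_2=J_1J_2^{-1}$. Let $p_i$ be the fixed point of $T_i$. By Proposition \ref{prop-gf} and \cite{Bow}, the orbifold with boundary $(\HdC\cup\Omega)/\Gamma$ is the union of a compact set and the interiors of two disjoint cusp regions $U_i/\la T_i\ra$. Here $U_i$ is closed in $\Hbar-\{p_i\}$.

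There is a diffeomorphism $\Phi_i:\Hbar-\{p_i\}\to\Hbar-\{p_i'\}$ conjugating $T_i$ to $T_i'$, which tends smoothly to the identity on compact sets as $\Gamma'\to\Gamma$. For the unipotent map $T_1$ we can take an isometry. For the screw parabolic map $T_2$ we compose an isometry with a twist $(\zeta,v,u)\mapsto(e^{i\delta v}\zeta,v,u)$, in horospherical coordinates centred on the axis. Apply the Ehresmann--Thurston construction \cite[I.1.7]{CEG} over the compact part. For $\Gamma'$ close enough to $\Gamma$, it gives an equivariant local diffeomorphism of manifolds with boundary
$$
D:\HdC\cup\Omega\longrightarrow\Hbar
$$
that equals $\Phi_i$ on $U_i$.

The metric pulled back by $D$ to $\HdC/\Gamma$ is complete. A path of finite length cannot accumulate on $\Omega/\Gamma$, because $D$ is a local diffeomorphism up to the boundary. Nor can it escape through a cusp region, which is isometric to a closed subset of $\HdC/\la T_i'\ra$. Hence $D:\HdC\to\HdC$ is a covering, and so a bijection. Being a local diffeomorphism, $D$ is then injective on $\Omega$ as well. Thus $\Gamma'$ acts properly on the open set $\HdC\cup D(\Omega)$, and $D(\Omega)\subset\Omega'$.

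Suppose that $p\in\Omega'-D(\Omega)$. The image under $D$ of the lift of the compact part is closed in $\HdC\cup\Omega'$, so a small ball about $p$ avoids it. The intersection of this ball with $\HdC$ is connected, so it lies in a single translate of some $\Phi_i(U_i)$. Then $p$ belongs to this translate or is its parabolic fixed point, and both are impossible. So $D$ induces a homeomorphism from $\Omega/\Gamma$ to $\Omega'/\Gamma'$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bow} B.~H. Bowditch, Geometrical finiteness with variable negative curvature, \textit{Duke Math. J.} 77 (1995), 229--274.

\bibitem{CEG} R.~D. Canary, D.~B.~A. Epstein and P.~Green, Notes on notes of Thurston, in \textit{Analytical and Geometric Aspects of Hyperbolic Space}, LMS Lecture Notes 111 (1987), 3--92.

\bibitem{FK} E.~Falbel and P.-V. Koseleff, A circle of modular groups in ${\rm PU}(2,1)$, \textit{Math. Res. Lett.} 9 (2002), 379--391.

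\bibitem{FP} E.~Falbel and J.~R. Parker, The moduli space of the modular group in complex hyperbolic geometry, \textit{Invent. Math.} 152 (2003), 57--88.

\bibitem{Gold} W.~M. Goldman, \textit{Complex Hyperbolic Geometry}, Oxford University Press, 1999.

\bibitem{GP} W.~M. Goldman and J.~R. Parker, Complex hyperbolic ideal triangle groups, \textit{J. Reine Angew. Math.} 425 (1992), 71--86.

\bibitem{GoP} K.~Gongopadhyay and A.~Pratoussevitch, Trapping regions and a short proof of the Goldman--Parker conjecture, arXiv:2611.34289.

\bibitem{GuP} N.~Gusevskii and J.~R. Parker, Complex hyperbolic quasi-Fuchsian groups and Toledo's invariant, \textit{Geom. Dedicata} 97 (2003), 151--185.

\bibitem{KL} M.~Kapovich and B.~Liu, Geometric finiteness in negatively pinched Hadamard manifolds, \textit{Ann. Acad. Sci. Fenn. Math.} 44 (2019), 841--875.

\bibitem{Law} S.~Lawton, Generators, relations and symmetries in pairs of $3\times3$ unimodular matrices, \textit{J. Algebra} 313 (2007), 782--801.

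\bibitem{PW1} J.~R. Parker and P.~Will, Complex hyperbolic free groups with many parabolic elements, \textit{Contemp. Math.} 639 (2015), 327--348; arXiv:1312.3795.

\bibitem{PW2} J.~R. Parker and P.~Will, A complex hyperbolic Riley slice, \textit{Geom. Topol.} 21 (2017), 3391--3451; arXiv:1510.01505.

\bibitem{S1} R.~E. Schwartz, Ideal triangle groups, dented tori, and numerical analysis, \textit{Ann. of Math.} 153 (2001), 533--598.

\bibitem{S2} R.~E. Schwartz, Degenerating the complex hyperbolic ideal triangle groups, \textit{Acta Math.} 186 (2001), 105--154.

\bibitem{S3} R.~E. Schwartz, A better proof of the Goldman--Parker conjecture, \textit{Geom. Topol.} 9 (2005), 1539--1601.

\bibitem{Serre} J.-P. Serre, \textit{Trees}, Springer, 1980.

\bibitem{W} P.~Will, Traces, cross-ratios and 2-generator subgroups of ${\rm SU}(2,1)$, \textit{Canad. J. Math.} 61 (2009), 1407--1436.

\end{thebibliography}
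\end{document}
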